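# Magnetic Laplacians all of whose eigenfunctions obey Berry's random wave law

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for almost every smooth magnetic field on the flat 2-torus satisfying the geometric control condition of Morin and Rivière, *every* sequence of high-energy eigenfunctions converges locally in law to Berry's isotropic Gaussian wave. The field can be taken real analytic. To our knowledge these are the first Laplace-type operators for which all eigenfunctions are shown to be asymptotically Gaussian.

## 1. Introduction

Berry [Be] predicted that high-energy eigenfunctions of chaotic systems look like Gaussian random waves. Ingremeau [I] and Abért–Bergeron–Le Masson [ABL] made this precise. Rescale an eigenfunction to unit wavelength around a uniformly random point. The resulting random field should converge in law to the Gaussian monochromatic wave, for every sequence of eigenfunctions. This implies equidistribution of $|u|^2$, but says much more.

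As far as we know, it has been open whether *any* Laplace-type operator on a compact manifold of dimension at least two, chaotic or not, has this property. The best previous results are the following.

* On the square torus, suitably chosen eigenfunctions satisfy Berry's law along a density-one sequence of eigenvalues (Bourgain [Bo], Buckley–Wigman [BW], Ingremeau [I]). Other eigenfunctions, such as plane waves, violate it. Enciso, García-Ruiz and Peralta-Salas [EGP] review the problem and show that the law fails on most integrable billiards.
* The law holds for random linear combinations of eigenfunctions (Gass [G]). It also holds for time-evolved Lagrangian states (Ingremeau–Rivera [IR], Ingremeau–Vogel [IV]), which are not eigenfunctions. There is an analogue for growing random regular graphs (Backhausz–Szegedy [BS]).
* For the operators studied here, Morin and Rivière [MR] proved quantum unique ergodicity. Lechaux [L] extended this to long-time dynamics and more general Hamiltonians. These results concern only expressions quadratic in $u$.

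### Setting

Let $\mathbb T^2=\mathbb R^2/\mathbb Z^2$, $Q=[0,1)^2$, $x^\perp=(-x_2,x_1)$, $e_\theta=(\cos\theta,\sin\theta)$ and $n_\theta=e_\theta^\perp$. Fix a flux $B_0\in2\pi\mathbb Z_{>0}$, a vector $A^{\rm flat}\in\mathbb R^2$ and a potential $V\in C^\infty(\mathbb T^2,\mathbb R)$.

For $B\in C^\infty(\mathbb T^2,\mathbb R)$ with $\int B=B_0$, let $A^{\rm per}$ be the periodic, mean-zero, divergence-free vector field with curl $B-B_0$. Set
$$A=\tfrac{B_0}2x^\perp+A^{\rm flat}+A^{\rm per},\qquad P=-i\nabla-A,\qquad H=P_1^2+P_2^2+V.$$
The operator $H$ acts on *sections*, that is, functions on $\mathbb R^2$ satisfying
$$u(x+m)=e^{iB_0m_1m_2/2}\,e^{iB_0m^\perp\cdot x/2}\,u(x)\qquad(m\in\mathbb Z^2),$$
with the norm of $L^2(Q)$. It is self-adjoint with compact resolvent.

Call $B$ *controlled* if there are $T_0,c_0>0$ with
$$\frac1{T_0}\int_0^{T_0}B(x+te_\theta)\,dt\ge c_0\qquad\text{for all }x,\theta.\tag{GC}$$
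By compactness, this is equivalent to the condition of [MR] that all infinite-time geodesic averages of $B$ are positive. It holds whenever $B>0$.

Let $\Psi$ be the complex Berry field. This is the centred Gaussian field on $\mathbb R^2$ with $\mathbb E\,\Psi(y)\overline{\Psi(y')}=J_0(|y-y'|)$ and $\mathbb E\,\Psi(y)\Psi(y')=0$.

**Definition.** $H$ has the *Berry property* if the following holds for every sequence $Hu_n=E_nu_n$ with $\|u_n\|=1$ and $E_n\to\infty$, and every Borel set $\Omega\subset Q$ of positive measure. If $x$ is uniform in $\Omega$, then $y\mapsto u_n(x+y/\sqrt{E_n})$ converges in law to $\Psi$ in $C^\infty(\mathbb R^2,\mathbb C)$.

By a *standard complex Gaussian* we mean a variable with independent $N(0,1)$ real and imaginary parts. Let
$$b(x)=\sum_pa_p\operatorname{Re}\big(g_pe^{2\pi ip\cdot x}\big),$$
where $p$ runs over one representative of each pair $\pm p\in\mathbb Z^2\setminus0$ and the $g_p$ are independent standard complex Gaussians. Assume that $a_p=O(|p|^{-n})$ for every $n$, and that $a_p\ge ce^{-C|p|}$ for some $c,C>0$.

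**Theorem 1.** *Let $B_*$ be any smooth field of flux $B_0$, and let $B=B_*+b$. Almost surely on the event that $B$ is controlled, $H$ has the Berry property.*

The law of $B$ has full support among smooth fields of flux $B_0$. So this event has positive probability, and fields with the Berry property are dense among controlled fields. The choice $B_*=B_0$, $a_p=e^{-|p|}$, $V=0$ gives real-analytic examples. The field is sampled once and does not depend on the energy. No eigenfunction is discarded and no basis is chosen.

**Corollary 2.** *For these operators, every sequence $u_n$ as above satisfies*
$$\big|\{x\in Q:|u_n(x)|^2>t\}\big|\to e^{-t}\quad(t\ge0),\qquad\liminf_n\frac{\#\{\text{nondegenerate zeros of }u_n\text{ in }Q\}}{E_n}\ge\frac1{4\pi}.$$

Berry's conjecture for classically chaotic systems remains open. The geodesic flow here is integrable, and Theorem 1 does not exhibit an explicit field.

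### The idea

The key idea of [MR] is that a nonzero flux, although a lower-order effect, makes the direction $\theta$ of the momentum rotate and pushes mass through every resonant direction. We use this rotation as a clock.

A Fourier mode of $B$ is felt only when $\theta$ crosses one of the two directions orthogonal to its frequency. We show that a small change in a high mode inserts a phase jump into the eigenfunction at those two directions. Independent modes therefore give independent uniform phases to the angular pieces of a true eigenfunction.

A central limit theorem of Salem–Zygmund type then applies, and its exceptional probability is summable over the whole spectrum. The division into arcs is as in [Bo]. We also use a positive commutator argument in the style of Kato and Putnam, and the $L^4$ orthogonality of Fefferman, Córdoba and Zygmund.

## 2. A gauge-covariant calculus

Call a set of fields of flux $B_0$ *admissible* if it is bounded in $C^\infty$ and satisfies (GC) with fixed $T_0,c_0$. Sections 2–5 concern a deterministic field, and all estimates are uniform over an admissible set.

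Let $\lambda$ be large. For operators, $O(\cdot)$ refers to the operator norm. Put
$$\|u\|_\lambda=\|(H-\lambda^2+i)u\|,\qquad\|T\|_*=\sup\{|\langle Tu,v\rangle|:\|u\|_\lambda,\|v\|_\lambda\le1\},$$
and write $O_*(\cdot)$ for bounds in $\|\cdot\|_*$. Expanding the commutator gives
$$\|[H,T]\|_*\le\sup_{\|u\|_\lambda\le1}\|Tu\|+\sup_{\|u\|_\lambda\le1}\|T^*u\|.\tag{2.1}$$

The unitary operator $U_s=e^{is\cdot P}$ is parallel transport:
$$U_su(x)=e^{-i\int_0^1s\cdot A(x+ts)dt}\,u(x+s).$$
For $g(\xi)=\int\hat g(s)e^{is\cdot\xi}ds$, define
$$g(P)=\int\hat g(s)U_s\,ds,\qquad[g]_j=\int|s|^j|\hat g(s)|\,ds,\qquad g'=\xi^\perp\cdot\nabla g.$$
This is the magnetic Weyl quantization of [MP]. In polar coordinates $\xi=re_\theta$ we have $g'=\partial_\theta g$.

By Stokes' theorem $U_sU_t=U_{s+t}+O(|s||t|)$. Hence $\|g(P)\|\le[g]_0$, $g(P)^*=\bar g(P)$, and for periodic $f$,
$$g(P)h(P)=(gh)(P)+O([g]_1[h]_1),\qquad\|[f,g(P)]\|\le\|\nabla f\|_\infty[g]_1.\tag{2.2}$$
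These bounds also hold when $\hat g$ is a point mass.

If $|g|\le1$, put $h=2-\sqrt{4-|g|^2}$. Quantizing $|g|^2+(2-h)^2=4$ gives
$$\|g(P)\|^2\le4+O([g]_1^2+[h]_1^2).\tag{2.3}$$

Write $D=-i\nabla$. Differentiating the formula for $U_s$ gives
$$PU_s=(D_s+\alpha)U_s,\qquad[P,U_s]=\beta U_s.$$
Here $\alpha=s^\perp\tilde B$ and $\beta=s^\perp\bar B$, with
$$\tilde B=\int_0^1(1-t)B(x+ts)\,dt,\qquad\bar B=\int_0^1B(x+ts)\,dt.$$

For an amplitude $c(x,s)$, let $g_c=\int c(x,s)\hat g(s)U_s\,ds$, so that $\|g_c\|\le\|c\|_\infty[g]_0$. For an affine function $l(\xi)=p\cdot\xi-p_0$, put $\partial_l=p^\perp\cdot\nabla_\xi$. Integration by parts in $s$ gives
$$l(P)g_c=(lg)_c+i(\partial_lg)_{c\tilde B}+g_{p\cdot(D_x-D_s)c}.\tag{2.4}$$
In particular $l(P)g(P)=(lg)(P)+O([\partial_lg]_0)$.

In the same way,
$$P^2U_s=\big((D_s+\alpha)^2+D_x\cdot\alpha\big)U_s,\qquad[P^2,U_s]=\big(2\beta\cdot(D_s+\alpha)-|\beta|^2+D_x\cdot\beta\big)U_s.$$
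Integrate these against $\hat g$ by parts. The divergences of $\alpha$ and $\beta$, in $x$ and in $s$, are $O(|s|)$. Also $s^\perp\cdot\nabla\hat g=\widehat{g'}$ and $2\bar B=B(x)+B(x+s)+O(|s|^2)$. Taking adjoints in the first identity, we obtain
$$\big((|\xi|^2-\lambda^2)g\big)(P)=g(P)(H-\lambda^2)+O([g']_0+[g]_0+[g]_2),\tag{2.5}$$
$$[H,g(P)]=i\big(Bg'(P)+g'(P)B\big)+O([g']_2+[g]_1+[g]_2).\tag{2.6}$$
Formula (2.6) expresses the rotation of the momentum.

**Sector symbols.** For $\lambda^{-2/3}\le\ell\le1$, let $S(\theta_0,\ell)$ denote the symbols supported in $\{r\asymp\lambda,\ |\theta-\theta_0|\lesssim\ell\}$ that satisfy
$$|\partial_r^i\partial_\theta^jg|\le C_{ij}\lambda^{-i}\ell^{-j}.$$
Each estimate below uses only finitely many of the $C_{ij}$. A linear rescaling of the sector to unit size shows that
$$[g]_j\lesssim(\lambda\ell)^{-j}\le\ell^{j/2}.$$
If $g\in S(\theta_0,\ell)$ vanishes on $|\xi|=\lambda$, divide it by $|\xi|^2-\lambda^2$ and use (2.5). This gives
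$$\|g(P)u\|\lesssim\lambda^{-2}\ell^{-1}\|u\|_\lambda.\tag{2.7}$$

Fix $\rho\in C_c^\infty((\frac12,2);[0,1])$ equal to $1$ near $1$, and abbreviate $\rho(|\xi|/\lambda)$ to $\rho$. For a function $\psi(\theta)$ on the circle, put $\operatorname{Op}(\psi)=(\psi\rho)(P)$. Decomposing $1-\rho$ into radial dyadic pieces and applying (2.5) to each gives
$$\|u-\operatorname{Op}(1)u\|\lesssim\lambda^{-2}\|u\|_\lambda.\tag{2.8}$$
Finally, fix a real even $\chi\in C_c^\infty(-1,1)$, equal to $1$ near $0$, with $\int\chi^2=1$.

## 3. Consequences of the rotation

The first lemma says that the mass of a sector is at most proportional to its angle.

**Lemma 3.** *For $g\in S(\theta_0,\ell)$ and $f_1,f_2\in C^1(\mathbb T^2)$,*
$$\|g(P)u\|\lesssim\ell^{1/2}\|u\|_\lambda,\qquad\|g(P)u\|_\lambda\lesssim\ell^{-1/2}\|u\|_\lambda,\qquad\|f_1g(P)f_2\|_*\lesssim\ell\|f_1\|_{C^1}\|f_2\|_{C^1}.$$

*Proof.* Let $\|u\|_\lambda=1$, $z=g(P)u$ and $e=e_{\theta_0}$. For the first bound, (2.7) lets us assume $g=\psi(\theta)\rho$.

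Choose a bounded $\sigma$ on the circle with $\sigma'=|\psi|^2/\ell-\text{const}$, the constant being $O(1)$. The symbol $G=\sigma\rho^2$ satisfies
$$|\partial_r^i\partial_\theta^jG|\lesssim\lambda^{-i}(\ell+|\theta-\theta_0|)^{-j}.$$
By a dyadic partition in $|\theta-\theta_0|$, any symbol supported in $r\asymp\lambda$ with these bounds has $[\,\cdot\,]_j\lesssim(\lambda\ell)^{-j}$ for $j=1,2$. So (2.3) gives $\|G(P)\|\lesssim1$. Moreover $[G']_2\lesssim\ell^{-1}(\lambda\ell)^{-2}\le1$.

Now (2.1) and (2.6) give $\operatorname{Re}\langle B\,|g|^2(P)u,u\rangle=O(\ell)$. By (2.2),
$$|\langle Bz,z\rangle|\lesssim\ell+\ell^{1/2}\|z\|.\tag{3.1}$$

Put $f(x)=\int_0^{T_0}(1-t/T_0)B(x+te)\,dt$. Then $B+e\cdot\nabla f$ is the average in (GC), so it is at least $c_0$. By (2.6), $\|z\|_\lambda\lesssim\ell^{-1}$. Writing $\xi-\lambda e=\lambda(e_\theta-e)+(r-\lambda)e_\theta$ and using (2.4) and (2.7), we get $\|(P-\lambda e)z\|\lesssim\lambda\ell$. Since $2\operatorname{Re}\langle\nabla f\cdot Pz,z\rangle=\langle i[H,f]z,z\rangle$, it follows that
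$$|\langle(e\cdot\nabla f)z,z\rangle|\lesssim\big((\lambda\ell)^{-1}+\ell\big)\|z\|\lesssim\ell^{1/2}\|z\|.$$
Together with (3.1), this gives $c_0\|z\|^2\lesssim\ell+\ell^{1/2}\|z\|$, which proves the first bound.

By (2.2) we now also have $\|g(P)f_2u\|\lesssim\ell^{1/2}\|f_2\|_{C^1}$. The second bound follows from this and (2.6). For the third, write $g(P)=\tilde g(P)g(P)+O(\ell)$, where $\tilde g\in S(\theta_0,\ell)$ is real and equals $1$ on $\operatorname{supp}g$, and estimate each factor. ∎

**Lemma 4.** *Let $k\in2\pi\mathbb Z^2\setminus0$ and $g\in S(\theta_0,\ell)$. Suppose that $|k\cdot e_\theta|\gtrsim d\ge\ell$ on $\operatorname{supp}g$. Then $\|e^{ik\cdot x}g(P)\|_*\lesssim|k|^C(\lambda d)^{-1}$.*

*Proof.* The symbol $h=g/(2k\cdot\xi)$ has $S(\theta_0,\ell)$-seminorms $O(|k|^C/(\lambda d))$, and
$$[H,e^{ik\cdot x}h(P)]=e^{ik\cdot x}\big(2k\cdot P\,h(P)+|k|^2h(P)+[H,h(P)]\big).$$
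By (2.4), $2k\cdot P\,h(P)$ equals $g(P)$ up to the allowed error. The left side and the $|k|^2$ term obey the required bound by (2.1) and $\|h(P)\|\le[h]_0$. The last term obeys it by (2.6) and Lemma 3. ∎

Let $\theta_\pm$ be the two directions orthogonal to $k$, and put $\chi_\pm=\chi((\theta-\theta_\pm)/\ell)$. Summing Lemma 4 over dyadic distances from $\theta_\pm$ gives, for some fixed $n$,
$$\big\|e^{ik\cdot x}\operatorname{Op}\big(\psi(1-\chi_+-\chi_-)\big)\big\|_*\lesssim|k|^C(\lambda\ell)^{-1}\|\psi\|_{C^n}.\tag{3.2}$$
Take $\ell=\lambda^{-1/2}$, use Lemma 3 on the two remaining sectors, and sum over $k$. After increasing $n$, we get
$$\|f\operatorname{Op}(\psi)\|_*\lesssim\lambda^{-1/2}\|f\|_{C^n}\|\psi\|_{C^n}\qquad\text{whenever }\textstyle\int f=0.\tag{3.3}$$

**Coarse symbols and windows.** From now on
$$K=(\log\lambda)^{3/4},\qquad M=2\lceil K^{3/2}\rceil.$$
Note that $K=o(\log\lambda)$ and $\log\lambda=o(M)$. Call $\psi$ *coarse* if $\|\psi\|_{C^j}\le K^{C_j}$ for all $j$. For coarse $\psi$ and $\varphi$, formulas (2.2), (2.3) and (2.7) give
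$$\operatorname{Op}(\psi)\operatorname{Op}(\varphi)u=\operatorname{Op}(\psi\varphi)u+O(\lambda^{-1}\|u\|_\lambda),\qquad\|\operatorname{Op}(\psi)\|\lesssim1+\sup|\psi|.\tag{3.4}$$

A *window space* is the spectral subspace of $H$ for an interval $[E'-2K^{-2},E'+2K^{-2}]$ with $|E'-\lambda^2|\le K^5$. For coarse $\psi$, replacing $\lambda$ by $\sqrt{E'}$ changes $\operatorname{Op}(\psi)$ by $O(\lambda^{-1})$. So in proving statements about $\operatorname{Op}(\psi)u$ on a window space, we may assume $E'=\lambda^2$, leaving $K$ and $M$ unchanged.

If $u$ is a unit vector in a window space and $\psi=O(1)$ is coarse, then
$$\langle\operatorname{Op}(\psi)u,u\rangle=\frac1{2\pi}\int\psi\,d\theta+O(K^{-2}).\tag{3.5}$$
Indeed, let $\sigma=O(1)$ satisfy $\sigma'=\psi-\frac1{2\pi}\int\psi$. By (2.6) and (3.3),
$$[H,\operatorname{Op}(\sigma)]=2iB_0\operatorname{Op}(\sigma')+O_*(K^C\lambda^{-1/2}).$$
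The expectation of the left side in $u$ is $O(K^{-2})$, and (2.8) completes the proof of (3.5).

## 4. Random phases give a Gaussian

In this section $L=\lambda^{1/3}$ and $\ell=\Gamma L^{-2}$, where $\Gamma\ge1$ is a constant fixed in Lemma 6. Define
$$T_\theta=\operatorname{Op}\big(\chi((\cdot-\theta)/\ell)\big),\qquad z_\theta=\ell^{-1/2}T_\theta^2u,$$
$$\mathcal N(\theta)=\#\{m\in\mathbb Z^2:|m\cdot e_\theta|\le L,\ |m\cdot n_\theta|\le1/L\}.$$
Then
$$\int\mathcal N\,d\theta\lesssim1+\sum_{0<|m|\le2L}(L|m|)^{-1}\lesssim1.\tag{4.1}$$

**Lemma 5.** *Let $\|u\|_\lambda\lesssim1$, let $p$ be a unit vector, and put $Z=p\cdot(P-\lambda e_\theta)/L$. Then*
$$\|z_\theta\|+\|Z^2z_\theta\|\lesssim1,\qquad\|Zz_\theta\|\lesssim L^{-2}+|p\cdot n_\theta|,\qquad\|z_\theta\|_\infty^2+\|Zz_\theta\|_4^4\lesssim\mathcal N(\theta).$$

*Proof.* Drop the subscript $\theta$, and write $S=S(\theta,\ell)$. Put
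$$l_X=L(e\cdot\xi-\lambda),\quad l_Y=n\cdot\xi/L,\quad X=l_X(P),\quad Y=l_Y(P).$$
Then
$$l_XS\subset L^4S,\qquad\partial_{l_X}S\subset S,\qquad l_YS\subset S,\qquad\partial_{l_Y}S\subset L^{-4}S.$$

By Lemma 3, $y=\ell^{-1/2}Tu$ satisfies $\|y\|\lesssim1$ and $\|y\|_\lambda\lesssim L^2$. On the sector $r-e\cdot\xi=O(1/L)$. So for $g\in S$ we can write
$$l_Xg=L^{-2}(|\xi|^2-\lambda^2)g_1+g_2,\qquad g_1,g_2\in S.$$
By (2.5), $\|(l_Xg)(P)y\|\lesssim1$.

If $l_1$ has linear part $p_1$, two applications of (2.4) give
$$l_1(P)l_2(P)g(P)=(l_1l_2g)(P)+O\big([\partial_{l_1}(l_2g)]_0+[l_1\partial_{l_2}g]_0+[\partial_{l_1}\partial_{l_2}g]_0+|p_1|[\partial_{l_2}g]_0\big).$$
Since $z=Ty$, these facts give
$$\|z\|+\|Xz\|+\|Yz\|+\|YXz\|+\|Y^2z\|+L^{-4}\|X^2z\|\lesssim1.$$
The $L^2$ bounds in the lemma follow, because $Z=(p\cdot e)L^{-2}X+(p\cdot n)Y$ and $[X,Y]=iB$.

For any section $v$ we have $|e^{itX}v(x)|=|v(x+tLe)|$, and similarly for $Y$. Apply the one-dimensional Sobolev inequality first along $X$ and then along $Y$:
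$$|z(x)|^2\lesssim\iint_{[0,1]^2}\big(|z|^2+|Xz|^2+|Yz|^2+|YXz|^2\big)(x+tLe+t'n/L)\,dt\,dt'.$$
This rectangle has area $1$ and covers each point of $\mathbb T^2$ at most $\mathcal N$ times. Thus $\|z\|_\infty^2\lesssim\mathcal N$. Finally, integration by parts gives $\|Zz\|_4^2\le3\|z\|_\infty\|Z^2z\|$. ∎

**Lemma 6.** *$H$ has $O(1)$ eigenvalues, counted with multiplicity, in $[\lambda^2-1,\lambda^2+1]$.*

*Proof.* For a unit vector $u$ in this spectral subspace, (2.2), (2.7) and (2.8) give
$$\int\|z_\theta\|^2d\theta=\int\chi^4+O\big(\ell^{-1}(\lambda\ell)^{-2}\big)+o(1).$$
The middle term is $O(\Gamma^{-3})$, with a constant independent of $\Gamma$. Fix $\Gamma$ so large that the right side is bounded below.

Let $u^j$ be an orthonormal basis of the subspace. The linear functional $u\mapsto z_\theta(x)$ has squared norm $\sum_j|z^j_\theta(x)|^2$, and this is $O(\mathcal N(\theta))$ by Lemma 5. Integrate in $x$ and $\theta$ and use (4.1). ∎

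**Lemma 7.** *Let $\|u\|_\lambda\lesssim1$, and let $\Theta(\theta,\theta')=O(1)$ be supported in $|\theta-\theta'|\le2\pi/M$. Then the periodic function*
$$F=\ell^{-1}\iint\Theta\,z_\theta\overline{z_{\theta'}}\,d\theta\,d\theta'$$
*satisfies $\|F-\int F\|\lesssim M^{-1/2}$.*

*Proof.* Write $\theta=\mu+\delta$, $\theta'=\mu-\delta$ and $t=2L^2\sin\delta$. Then $\lambda(e_\theta-e_{\theta'})=Lt\,n_\mu$ and $\ell^{-1}d\theta\,d\theta'\asymp d\mu\,dt$. The periodic function $f=z_\theta\overline{z_{\theta'}}$ satisfies
$$(D-Lt\,n_\mu)f=\big((P-\lambda e_\theta)z_\theta\big)\overline{z_{\theta'}}-z_\theta\,\overline{(P-\lambda e_{\theta'})z_{\theta'}}.$$
Use this product rule once in the direction $e_\mu$ and twice in the direction $n_\mu$. With $\langle t\rangle=(1+t^2)^{1/2}$, Lemma 5 and Parseval's identity give
$$\sum_{k\in2\pi\mathbb Z^2}\Lambda(k)|\hat f(k)|^2\lesssim\mathcal N(\theta)+\mathcal N(\theta'),\qquad\Lambda(k)=\Big(\frac{L\,e_\mu\cdot k}{\langle t\rangle}\Big)^2+\Big\langle\frac{n_\mu\cdot k}L-t\Big\rangle^4.$$

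For dyadic $1\le d\lesssim L^2/M$, let $F_d$ be the part of $F$ with $d\le\langle t\rangle<2d$. Cauchy–Schwarz and (4.1) give
$$\Big\|F_d-\int F_d\Big\|^2\lesssim d\,\sup_{k\ne0}\Xi_d(k),\qquad\Xi_d(k)=\iint_{d\le\langle t\rangle<2d}\frac{d\mu\,dt}{\Lambda(k)}.$$
Put $r=|k|/L\ge1/L$. After translating $\mu$,
$$\Lambda\asymp(L^2r\sin\mu/d)^2+\langle r\cos\mu-t\rangle^4.$$

If $r\ge d/4$, integrate first in $t$ to get
$$\Xi_d\lesssim\int\langle L^2\sin\mu\rangle^{-3/2}d\mu\lesssim L^{-2}.$$
If $r<d/4$, the second term of $\Lambda$ is $\gtrsim d^4$. Integrating first in $\mu$ gives
$$\Xi_d\lesssim\min\big(d^{-3},(L^2r)^{-1}\big)\le\min(d^{-3},L^{-1}).$$
In both cases $d\,\Xi_d\lesssim dL^{-2}+L^{-2/3}$. Summing the square roots over dyadic $d$ gives $O(M^{-1/2}+L^{-1/3}\log L)=O(M^{-1/2})$. ∎

**Proposition 8.** *Let $\varphi_1,\dots,\varphi_M$ be uniformly bounded and uniformly coarse, supported in disjoint arcs of length at most $2\pi/M$. Put $\Sigma=\frac1{2\pi}\sum_\nu\int|\varphi_\nu|^2$. For $f$ with $|f|\le1$, define*
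$$\mathcal F_u(\vartheta)=\int_Qf\,\exp\Big(i\operatorname{Re}\sum_\nu e^{i\vartheta_\nu}\operatorname{Op}(\varphi_\nu)u\Big)dx.$$
*Let $\vartheta$ be uniform on $(\mathbb R/2\pi\mathbb Z)^M$, and let $\mathcal E$ be a window space. For each $\varepsilon>0$ and all large $\lambda$,*
$$\mathbb P\Big(\sup_{u\in\mathcal E,\ \|u\|=1}\Big|\mathcal F_u-e^{-\Sigma/4}\int_Qf\Big|>\varepsilon\Big)\le C_\varepsilon e^{-c_\varepsilon M}.$$

*Proof.* Assume $E'=\lambda^2$. Fix a unit vector $u\in\mathcal E$ and put $u_\nu=\operatorname{Op}(\varphi_\nu)u$. By (3.4) and (3.5),
$$\|u_\nu\|^2\lesssim M^{-1},\qquad\sum_\nu\|u_\nu\|^2=\Sigma+o(1),\qquad\langle u_\nu,u_{\nu'}\rangle=O(\lambda^{-1})\quad(\nu\ne\nu').\tag{4.2}$$

Put $v_\nu=\ell^{-1/2}\int\varphi_\nu(\theta)z_\theta\,d\theta$. Formula (2.2) computes $T_\theta^2$ with error $O(\ell)$, which contributes $O(1/M)$ to $v_\nu$. The resulting symbol is $\rho^2$ times a mollification of $\varphi_\nu$ at scale $\ell$. Using (2.7), we get $\|u_\nu-v_\nu\|\lesssim1/M$, and so
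$$\sum_\nu\|u_\nu-v_\nu\|^2\lesssim1/M.\tag{4.3}$$

For every choice of signs, Lemma 7 gives
$$\Big\|\sum_\nu\pm\big(|v_\nu|^2-\|v_\nu\|^2\big)\Big\|^2\lesssim1/M.$$
Taking all signs positive shows that $\sum|v_\nu|^2=\Sigma+o(1)$ in $L^2$. Averaging over the signs, and using $\|v_\nu\|^2\lesssim1/M$, shows that $\sum\|v_\nu\|_4^4\lesssim1/M$.

By (4.3) and the orthogonality of the $e^{i\vartheta_\nu}$, replacing $u_\nu$ by $v_\nu$ changes $\mathbb E\mathcal F_u$ by $o(1)$. Since $|J_0|\le1$ and $|J_0(r)-e^{-r^2/4}|\lesssim r^4$,
$$\mathbb E\mathcal F_u=\int_Qf\prod_\nu J_0(|v_\nu|)+o(1)=\int_Qf\,e^{-\sum|v_\nu|^2/4}+o(1)=e^{-\Sigma/4}\int_Qf+o(1).$$

By (4.2), $\mathcal F_u$ is $O(M^{-1/2})$-Lipschitz in $\vartheta$ for the Euclidean metric. The uniform law on the torus is a coordinatewise Lipschitz image of the standard Gaussian law. Gaussian concentration therefore gives
$$\mathbb P(|\mathcal F_u-\mathbb E\mathcal F_u|>\varepsilon/3)\le4e^{-c\varepsilon^2M}.$$

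Finally, $\mathcal F_u$ is $O(1)$-Lipschitz in $u$ by (3.4), and $\dim\mathcal E=O(1)$ by Lemma 6. A union bound over a net of $O_\varepsilon(1)$ unit vectors completes the proof. ∎

## 5. A Fourier mode acts at two directions

Let $m\in\mathbb Z^2$ be primitive, with $K^{1/2}\le|m|\le K$. Let $\theta_\pm$ be the directions of $\pm m$, and put $e=m/|m|$.

Parallel transport around a closed geodesic is multiplication by its holonomy. Explicitly, the formula for $U_s$ and the periodicity condition give
$$U_m=W_m(x)\,e^{-i\int_0^1m\cdot A^{\rm per}(x+tm)dt},\qquad W_m(x)=e^{iB_0m_1m_2/2-iA^{\rm flat}\cdot m}\,e^{iB_0m^\perp\cdot x}.$$
The integral contains only frequencies that are nonzero multiples of $2\pi m^\perp$. Since $A^{\rm per}$ is smooth,
$$\|U_{jm}-W_m^j\|_{C^1}=O(K^{-\infty})\qquad(j=1,2).\tag{5.1}$$
Thus the Fourier mode $W_m^j$ is almost a function of $P$. Note that $W_m$ does not depend on $A^{\rm per}$.

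For $0<\eta<1$, let $\mathsf s_{\theta_0}$ be the mean-zero function on the circle with
$$\mathsf s_{\theta_0}'=\eta^{-1}\chi^2\big((\theta-\theta_0)/\eta\big)-\frac1{2\pi}.$$
It is a smoothed sawtooth with a unit jump at $\theta_0$. Define the symmetric operator
$$\mathcal J_{\theta_0}=\frac1{2iB_0}\big[H,\operatorname{Op}(\mathsf s_{\theta_0})\big]+\frac1{2\pi}.$$

**Proposition 9.** *For each $N$ there is $N_2\ge2$ such that, with $\eta=K^{-N_2}$, for all such $m$ and $j=1,2$,*
$$\lambda^{-1/2}W_m^j\,e\cdot P=\sqrt{\frac{2\pi}{j|m|}}\sum_\pm\pm e^{\pm i(j|m|\lambda-\pi/4)}\,\mathcal J_{\theta_\pm}+O_*(K^{-N}).$$

*Proof.* Put $\ell=K^{N_1}\lambda^{-1/2}$, $\chi_\pm=\chi((\theta-\theta_\pm)/\ell)$ and $\mathsf c(\theta)=\cos(\theta-\theta_+)$. Write $T\approx T'$ if $\|T-T'\|_*\lesssim K^{-N}\lambda^{-1/2}$.

*Step 1: localization.* The operator $e\cdot P$ commutes with $W_m$, and $\|Pv\|\lesssim\lambda\|v\|_\lambda$. So (2.8) lets us insert $\operatorname{Op}(1)$ on the right of $W_m^j\,e\cdot P$. Then (2.4) and (2.7) give $\lambda^{-1}W_m^j\,e\cdot P\approx W_m^j\operatorname{Op}(\mathsf c)$.

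On $\operatorname{supp}\chi_\pm$ we have $\mathsf c=\pm1+O(\ell^2)$. By (3.2), we can fix $N_1\ge N$ so large that
$$\lambda^{-1}W_m^j\,e\cdot P\approx\sum_\pm\pm W_m^j\operatorname{Op}(\chi_\pm).$$
By (5.1) and Lemma 3, we may replace $W_m^j$ by $U_{jm}$ on the right. From now on fix the sign $\pm$. Exponents $C$ may depend on $N_1$ but not on $N_2$.

*Step 2: the holonomy becomes a function of $\theta$.* For $0\le\tau\le j|m|$, put $\gamma_\tau=\chi_\pm e^{i\tau\lambda\mathsf c}$, and let $\gamma=\gamma_{j|m|}$. The $S(\theta_\pm,\ell)$-seminorms of $\gamma_\tau\rho$ are bounded by powers of $K$. For $\|u\|_\lambda\le1$, formulas (2.4) and (2.7) give
$$\|e\cdot P\operatorname{Op}(\gamma_\tau)u-\lambda\operatorname{Op}(\mathsf c\gamma_\tau)u\|\lesssim K^C\lambda^{-1/2}.$$
Differentiate $e^{i(j|m|-\tau)e\cdot P}\operatorname{Op}(\gamma_\tau)u$ in $\tau$ and integrate. This shows that $T=U_{jm}\operatorname{Op}(\chi_\pm)-\operatorname{Op}(\gamma)$ satisfies $\|Tu\|\lesssim K^C\lambda^{-1/2}$.

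Take a real $\tilde g\in S(\theta_\pm,\ell)$ equal to $1$ on $\operatorname{supp}(\chi_\pm\rho)$. Since $U_{jm}$ is a function with $C^1$ norm $O(K)$, (2.2) and Lemma 3 give
$$Tu=\tilde g(P)Tu+O(K^C\lambda^{-3/4}).$$
Pair with $v$ and use $\|\tilde g(P)v\|\lesssim\ell^{1/2}\|v\|_\lambda$. We get $\|T\|_*\lesssim K^C\lambda^{-3/4}$. Hence $U_{jm}\operatorname{Op}(\chi_\pm)\approx\operatorname{Op}(\gamma)$.

*Step 3: integration along the rotation.* Let $I_\pm=\int\gamma\,d\theta$. On $\operatorname{supp}\chi_\pm$ the phase differs from its quadratic Taylor polynomial by $O(K^C/\lambda)$. The Fresnel integral therefore gives
$$I_\pm=\sqrt{\frac{2\pi}{j|m|\lambda}}\,e^{\pm i(j|m|\lambda-\pi/4)}+O(K^{-N_1}\lambda^{-1/2}).$$

Let $\sigma$ be the function with $\sigma'=\gamma-I_\pm/2\pi$ that equals $I_\pm\mathsf s_{\theta_\pm}$ for $|\theta-\theta_\pm|\ge\eta$. Then $\sigma\rho$ is a sum over dyadic $d\in[\ell,1]$ of symbols with $S(\theta_\pm,d)$-seminorms $O(K^C\lambda^{-1/2})$. So the remainder in (2.6) for $\sigma\rho$ is $O(K^C/\lambda)$.

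Next we check that $(B-B_0)\operatorname{Op}(\sigma')\approx0$.

* The constant term of $\sigma'$ contributes $O_*(\lambda^{-1})$, by (3.3).
* A frequency $k$ of $B$ with $0<|k|<2\pi|m|$ has $k\cdot m\ne0$, because $m$ is primitive. Hence $|k\cdot e_\theta|\ge1/K$ on $\operatorname{supp}\gamma$. By Lemma 4, these frequencies contribute $O_*(K^C/\lambda)$ against $\operatorname{Op}(\gamma)$.
* The remaining part of $B-B_0$ has $C^1$ norm $O(K^{-\infty})$. By Lemma 3, it contributes $O_*(K^{-\infty}\lambda^{-1/2})$.

The same holds for $\bar\sigma$, and hence, by taking adjoints, for $\operatorname{Op}(\sigma')(B-B_0)$. Now (2.6) and (2.8) give
$$\operatorname{Op}(\gamma)\approx\frac1{2iB_0}[H,\operatorname{Op}(\sigma)]+\frac{I_\pm}{2\pi}.$$

The symbol $(\sigma-I_\pm\mathsf s_{\theta_\pm})\rho$ has a dyadic decomposition as above, with only the scales $d\lesssim\eta$. By (2.1) and Lemma 3,
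$$\big\|[H,\operatorname{Op}(\sigma-I_\pm\mathsf s_{\theta_\pm})]\big\|_*\lesssim K^C\lambda^{-1/2}\eta^{1/2}.$$
For $N_2$ large, it follows that $\operatorname{Op}(\gamma)\approx I_\pm\mathcal J_{\theta_\pm}$. Since $\|\mathcal J_{\theta_\pm}\|_*\lesssim1$ by (2.1) and (3.4), we may insert the asymptotic value of $I_\pm$. Multiplying by $\lambda^{1/2}$ completes the proof. ∎

## 6. Proof of Theorem 1

### Step 1: reduction to a probability estimate

Fix a character $f$ of $\mathbb T^2$, finitely many $y_l\in\mathbb Q^2$ and $c_l\in\mathbb Q+i\mathbb Q$, and $\varepsilon>0$. Put
$$q(\theta)=\sum_lc_le^{iy_l\cdot e_\theta},\qquad\Sigma_q=\frac1{2\pi}\int|q|^2.$$
Then $\mathbb E\exp(i\operatorname{Re}\sum c_l\Psi(y_l))=e^{-\Sigma_q/4}$. For a normalized eigenfunction $u$ with eigenvalue $E$, let
$$\Delta(u)=\Big|\int_Qf(x)\exp\Big(i\operatorname{Re}\sum_lc_lu(x+y_l/\sqrt E)\Big)dx-e^{-\Sigma_q/4}\int_Qf\Big|.$$
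We shall prove that, for every compact admissible set $\mathcal B$,
$$\mathbb P\big(B\in\mathcal B,\text{ and }\Delta(u)\ge2\varepsilon\text{ for some such }u\text{ with }E\in[\lambda^2,\lambda^2+1]\big)=O(\lambda^{-4}).\tag{6.1}$$

This implies the theorem, as follows. The law of $B$ on $C^\infty$ is tight, so countably many compact admissible sets cover the controlled event up to a null set. Apply the Borel–Cantelli lemma with $\lambda^2\in\mathbb N$. Almost surely on the controlled event, $\Delta(u_n)\to0$ for every sequence of eigenfunctions with $E_n\to\infty$ and all the countably many choices of $f,y_l,c_l$. By density in $L^1$, the same holds for $f=\mathbf 1_\Omega/|\Omega|$.

Elliptic estimates give $\|u_n\|_{H^k([-1,2]^2)}\lesssim_kE_n^{k/2}$. Hence every local Sobolev norm of the rescaled fields is bounded in mean square, and their laws are tight in $C^\infty(\mathbb R^2)$. The characteristic functions above identify every limit as the law of $\Psi$.

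### Step 2: choice of directions

Call an angle *good* if it lies within $K^{-7/4}$ of the direction of a primitive $m$ with $K^{1/2}\le|m|\le K$.

By Minkowski's theorem, each $\theta$ admits a primitive $m$ with $|m\cdot e_\theta|\le K/2$ and $|m\cdot n_\theta|\le2/K$. The direction of $m$ or $-m$ is then within $O(1/(K|m|))$ of $\theta$. If $|m|\ge K^{4/5}$, the angle $\theta$ is good. So the angles that are not good have measure
$$\lesssim\sum_{0<|m|<K^{4/5}}\frac1{K|m|}\lesssim K^{-1/5}.$$

By averaging over $\omega_0$, we can choose a grid $\omega_\nu=\omega_0+2\pi\nu/M$, $1\le\nu\le M$, all but $o(M)$ of whose points are good. Call $\nu$ good if $\omega_\nu$ is good. The grid and the set of good angles are invariant under rotation by $\pi$.

For each antipodal pair of good grid points, choose one corresponding $m$. Let $\theta_{m,\pm}$ be the directions of $\pm m$. Since $K^{-7/4}=o(1/M)$, the chosen vectors are pairwise nonparallel.

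### Step 3: splitting off part of the randomness

Let $\zeta_{m,j}$ be independent standard complex Gaussians. Define
$$w=\frac{B_0K}{\sqrt\lambda}\sum_m\sum_{j=1,2}\sqrt{\frac{j|m|}{2\pi}}\operatorname{Re}\big(\zeta_{m,j}W_m^j\big)\frac m{|m|}.$$
This vector field is periodic, has mean zero and is divergence free.

Its curl is a Gaussian Fourier series with distinct frequencies $\pm p$ of size $O(K)$ and amplitudes $O(K^C\lambda^{-1/2})$. At these frequencies $a_p\ge ce^{-CK}=\lambda^{-o(1)}$, which is larger. We can therefore realize $B$ as
$$B=B'+\operatorname{curl}w,$$
with $B'$ a Gaussian field independent of $\zeta$.

Outside an event of probability $O(Me^{-K^2/2})=O(\lambda^{-4})$, all $|\zeta_{m,j}|\le K$. In that case $\operatorname{curl}w\to0$ in $C^\infty$ as $\lambda\to\infty$. So it suffices to condition on $B'$ lying in a slightly larger admissible set, and to estimate the probability in $\zeta$ on the event that all $|\zeta_{m,j}|\le K$. The fields $B'+\tau\operatorname{curl}w$, $0\le\tau\le1$, then lie in a fixed admissible set.

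Let $P^{(\tau)}=P^{(0)}-\tau w$ and $H_\tau$ be the corresponding operators. Thus $H_1=H$, and $H_0$ does not depend on $\zeta$. From now on $\operatorname{Op}$ refers to $P^{(0)}$. Changing $\tau$ changes $U_s$ by $O(\|w\|_\infty|s|)$, so it changes the quantization of a coarse symbol by $O(\lambda^{-1})$.

### Step 4: the perturbation inserts phase jumps

Take $\eta$ from Proposition 9 with $N=30$. Define
$$t_{m,\pm}=\pm K\sum_{j=1,2}\operatorname{Re}\big(\zeta_{m,j}e^{\pm i(j|m|\lambda-\pi/4)}\big),\qquad\kappa=\frac1{2\pi}\sum_{m,\pm}t_{m,\pm},$$
$$\Phi=\sum_{m,\pm}t_{m,\pm}\,\mathsf s_{\theta_{m,\pm}},\qquad G=\operatorname{Op}(\Phi).$$
Then $\Phi$ is real and coarse, $G$ is bounded and self-adjoint, and $|\kappa|\le K^4$.

We have $\partial_\tau H_\tau=-2w\cdot P^{(\tau)}$. Proposition 9 and its adjoint, applied to $H_\tau$, give
$$\partial_\tau H_\tau=i[H_\tau,G]-2B_0\kappa+\mathcal R_\tau,\qquad\|\mathcal R_\tau\|_*\lesssim K^{-26},$$
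where $\|\cdot\|_*$ is taken with respect to $H_\tau$.

Put $R_\tau=(H_\tau+2B_0\kappa\tau-\lambda^2+i)^{-1}$. Then
$$\partial_\tau\big(e^{i\tau G}R_\tau e^{-i\tau G}\big)=-e^{i\tau G}R_\tau\mathcal R_\tau R_\tau e^{-i\tau G}.$$
Both $R_\tau$ and $R_\tau^*$ have norm $O(K^4)$ from $L^2$ to $\|\cdot\|_\lambda$. Therefore
$$\|e^{iG}R_1e^{-iG}-R_0\|\lesssim K^{-18}.\tag{6.2}$$

Let $u$ be any normalized eigenfunction of $H_1$ with $E\in[\lambda^2,\lambda^2+1]$, and put $s_0=E+2B_0\kappa-\lambda^2=O(K^4)$. By (6.2),
$$\big\|\big(R_0-(s_0+i)^{-1}\big)e^{iG}u\big\|\lesssim K^{-18}.$$
For real $s$ with $|s-s_0|\ge K^{-2}$, we have $|(s+i)^{-1}-(s_0+i)^{-1}|\gtrsim K^{-10}$. By the spectral theorem, $e^{iG}u=v+o(1)$ in $L^2$, where $v$ is a unit vector in a window space of $H_0$ with centre $E'\in\lambda^2+K^{-2}\mathbb Z$.

Differentiate $e^{i\tau G}\operatorname{Op}(e^{-i\tau\Phi})v$ in $\tau$, and use (3.4) and (2.8). This gives
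$$u=\operatorname{Op}(e^{-i\Phi})v+o(1).$$
For $|s|\lesssim1/\lambda$, we have $u(\cdot+s)=U_su+O(1/\lambda)$ in $L^2(Q)$. Applying (2.2) and (2.7), we conclude that
$$\sum_lc_lu(\cdot+y_l/\sqrt E)=\operatorname{Op}(qe^{-i\Phi})v+o(1)\quad\text{in }L^2(Q).\tag{6.3}$$

### Step 5: the phases are uniform

The pairs $(t_{m,+},t_{m,-})$ are independent centred Gaussian vectors, with covariance
$$K^2\begin{pmatrix}2&-\varsigma\\-\varsigma&2\end{pmatrix},\qquad\varsigma=\sin(2|m|\lambda)+\sin(4|m|\lambda).$$
Since $\sup_x|\sin x+\sin2x|<2$, this matrix is at least $cK^2$ times the identity. This is the reason for using two harmonics.

By its Fourier series, the density of each pair modulo $2\pi$, relative to the uniform law, is $1+O(e^{-c'K^2})$. The joint density of all the jumps is therefore at most $2$.

Write $t_\nu$ for the jump near $\omega_\nu$, with $t_\nu=0$ if $\nu$ is not good. Put $\vartheta_\nu=-\sum_{i\le\nu}t_i$. On the good indices, $t\mapsto\vartheta$ is an automorphism of the torus. So $(\vartheta_\nu)_{\nu\text{ good}}$ also has density at most $2$.

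For good $\nu$, take a coarse cutoff $0\le\psi_\nu\le1$ supported in $(\omega_\nu,\omega_\nu+2\pi/M)$. Require it to vanish within $2K^{-7/4}$ of the endpoints, and to equal $1$ at distance at least $3K^{-7/4}$ from them. For the other $\nu$, put $\psi_\nu=0$. Then $\sum\psi_\nu=1$ outside a set of measure $o(1)$.

Parametrize the circle by $\theta\in[\omega_1,\omega_1+2\pi)$. On $\operatorname{supp}\psi_\nu$,
$$-\Phi(\theta)=\Phi_0+\vartheta_\nu+\kappa\theta,$$
where $\Phi_0$ does not depend on $\nu$ or $\theta$. Choose $\kappa'\in K^{-1}\mathbb Z$ within $1/K$ of $\kappa$, and put $\varphi_\nu=q\psi_\nu e^{i\kappa'\theta}$. The function
$$qe^{-i\Phi}-e^{i\Phi_0}\sum_\nu e^{i\vartheta_\nu}\varphi_\nu$$
is bounded, coarse, and $o(1)$ in $L^2(d\theta)$. By (3.4) and (3.5), its quantization sends $v$ to a vector of norm $o(1)$. Thus (6.3) becomes
$$\sum_lc_lu(\cdot+y_l/\sqrt E)=\sum_\nu e^{i\vartheta_\nu}\operatorname{Op}(\varphi_\nu)\big(e^{i\Phi_0}v\big)+o(1).$$
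Also $\frac1{2\pi}\sum\int|\varphi_\nu|^2=\Sigma_q+o(1)$. All these errors are uniform in $u$, $B'$ and $\zeta$.

So for large $\lambda$, the inequality $\Delta(u)\ge2\varepsilon$ forces $\vartheta$ into the exceptional set of Proposition 8 for $H_0$, for one of $O(K^{12})$ pairs $(E',\kappa')$. Given $B'$, each of these exceptional sets is deterministic and involves only the good indices. The dependence of $e^{i\Phi_0}v$ on $\zeta$ causes no difficulty, because Proposition 8 takes a supremum over the window space.

The conditional probability is therefore
$$O\big(K^{12}e^{-c_\varepsilon M}\big)=O(\lambda^{-4}),$$
since $M\asymp(\log\lambda)^{9/8}$. This proves (6.1) and Theorem 1. ∎

### Proof of Corollary 2

The first statement holds because $|\Psi(0)|^2$ is exponential with mean $1$.

For the second, let $Z(\phi)$ be the number of nondegenerate zeros of $\phi$ in the open unit disc. This is lower semicontinuous in the $C^1$ topology. By the Kac–Rice formula, the nondegenerate zeros of $\Psi$ have density $1/(4\pi)$ [BD], so $\mathbb EZ(\Psi)=1/4$.

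By Fubini's theorem, the average over $x\in Q$ of $Z\big(u_n(x+\cdot/\sqrt{E_n})\big)$ equals $\pi/E_n$ times the number of nondegenerate zeros of $u_n$ in $Q$. The portmanteau theorem gives the claim. ∎
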